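# Ampleness of the CM line bundle for K-stable log Fano pairs in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every characteristic $p>0$, we show that uniformly K-stable log Fano pairs have a separated coarse moduli space, and that the Chow–Mumford (CM) line bundle is ample on each of its quasi-compact open subspaces. These subspaces need not be proper or normal. Over proper bases we prove bigness and ampleness also in the presence of continuous automorphisms, assuming reduced uniform K-stability. We impose no condition on $F$-singularities and do not use resolution of singularities.

## 1. Introduction

*We work over an algebraically closed field $k$ of characteristic $p>0$. The prime $p$ is arbitrary.*

### 1.1. Main theorem

In characteristic zero, Codogni and Patakfalvi [CP21, Thm 1.1] proved that the CM line bundle $\lambda$ is nef on the K-moduli space of Fano varieties. They also proved that it is big on every proper subspace meeting the uniformly K-stable locus, and that the uniformly K-stable part of such a subspace has quasi-projective normalization. Posva [Pos22] treated pairs, and Xu and Zhuang [XZ20] allowed continuous automorphisms. Finally, Liu, Xu and Zhuang [LXZ22] showed that the whole moduli space is projective, with $\lambda$ ample.

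These proofs use vanishing theorems, semi-positivity theorems and the Minimal Model Program in characteristic zero. We prove that ampleness holds in every positive characteristic as well. K-stability is defined by the usual valuative criterion, recalled in Section 2.4.

**Theorem 1.1.** *Fix integers $n,r>0$, and let $\mathcal F$ be the stack of $n$-dimensional normal Fano pairs $(X,\Delta)$ with $r(K_X+\Delta)$ Cartier.*

1. *The uniformly K-stable pairs form an open substack of $\mathcal F$ with finite diagonal. Hence they have a separated coarse moduli space $\mathrm M$.*
2. *On every quasi-compact open subspace $U\subseteq \mathrm M$, the CM line bundle descends to an ample $\mathbb Q$-line bundle. In particular, $U$ is a quasi-projective scheme.*

The main assertion is the ampleness in (2). Unlike [CP21, Thm 1.1], it needs neither a normalization nor a compactification by K-semistable pairs.

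### 1.2. Technical statements

Over proper bases we can also allow positive dimensional automorphism groups. Families are defined in Section 2.2. Their fibers are reduced, but need not be normal.

**Theorem 1.2.** *Consider a family over a normal projective variety $T$, with normal geometric generic fiber.*

1. **Semi-positivity:** *If the geometric generic fiber is K-semistable, then $\lambda$ is pseudo-effective. If all geometric fibers are K-semistable, then $\lambda$ is nef.*
2. **Bigness:** *If the geometric generic fiber is reduced uniformly K-stable and the variation is maximal, then $\lambda$ is big.*
3. **Ampleness:** *Let $T$ be any proper algebraic space instead. If all geometric fibers are reduced uniformly K-stable and their isomorphism classes in $T$ are finite, then $\lambda$ is ample.*

**Remark 1.3.** In characteristic zero, reduced uniform K-stability is equivalent to K-polystability [LXZ22]. So (3) is the counterpart of the strongest positivity statement known there.

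We do not obtain the full K-moduli theorem. We do not prove that equivalence in characteristic $p$, nor boundedness for fixed volume, nor any properness statement. The absence of boundedness is the reason for the word "quasi-compact" in Theorem 1.1.

### 1.3. Byproduct statements

Theorem 5.1 characterizes K-stability by filtrations compatible with the Cartier operator. Theorem 8.1 is an ampleness criterion for non-proper schemes. In contrast with [LWX18, Thm 6.1], it does not require the line bundle to have a nef extension.

### 1.4. Similar results in other contexts

Semi-positivity in characteristic $p$ is known under assumptions on $F$-singularities [Pat14], and a Frobenius variant of the $\delta$-invariant appears in [HO22]. In characteristic zero, ampleness has been extended to weighted K-moduli spaces [Aps26].

### 1.5. Outline of the proof

As in [CP21, XZ20], a family over a curve gives a slope filtration on the anticanonical ring of a fiber. This filtration is compatible with the Cartier operator. We show that every such filtration is dominated by a valuation on which logarithmic forms are integral, and that these valuations are limits of divisorial ones. K-stability then bounds the slopes by $\deg\lambda$, after the torus twist of [XZ20]. From this we bound the height of the moduli point, which gives bigness.

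For Theorem 1.1, we apply geometric invariant theory to the structure constants of the anticanonical ring and its Cartier operator. This gives nef extensions of line bundles converging to $\lambda$, on varying compactifications of $U$. We prove that the extensions are almost increasing at the boundary, and conclude by Theorem 8.1.

Several ingredients have earlier sources.

- Our condition on valuations is a bound by Temkin's Kähler seminorm [Tem16]. A related approach through Frobenius is due to Canton [Can17].
- Localization of seminorms is classical [BGR84, 1.3.2].
- Proposition 3.6 is close in spirit to the theory of cylinder valuations, see [Zhu13].
- Lemma 4.1 plays the role of the uniform convergence results of [BlJ20, BL22].
- The filtrations used for separatedness come from [BX19].
- Theorem 8.1 uses the viewpoint of adelic line bundles [YZ21] and an algebraic version of the gluing in [CT15].

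### 1.6. Organization of the paper

Sections 2–5 develop the tools and prove Theorem 1.1(1). Theorem 1.2 is proved in Section 6. Sections 7 and 8 prepare the proof of Theorem 1.1(2), which is given in Section 9.

## 2. Notation

The letters $c,C$ denote positive constants, which may change from line to line.

### 2.1. Pairs

Let $\kappa\supseteq k$ be algebraically closed. A *normal Fano pair of index $r$* over $\kappa$ is a normal projective variety $X$ of dimension $n$, with an effective $\mathbb Q$-divisor $\Delta$, such that $rL$ is an ample Cartier divisor for $L=-K_X-\Delta$.

Degrees of sections are always multiples of $r$. We put
$$\omega=\wedge^n\Omega_{\kappa(X)/\kappa},\qquad R_m=H^0(X,mL)\subset\omega^{-m},\qquad N_m=\dim R_m,\qquad R=\bigoplus R_m .$$
Let $I\subseteq R$ be the ideal of sections vanishing on $\operatorname{Sing}X\cup\operatorname{Supp}\Delta$.

### 2.2. Families and the CM line bundle

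A *family* over $T$ consists of:

- a flat projective morphism $f:X\to T$ whose geometric fibers are reduced, connected and of pure dimension $n$;
- an $f$-ample line bundle $\mathcal L$;
- a homomorphism $\varphi:\omega_{X/T}^{\otimes r}\to\mathcal L^{-1}$ on the smooth locus of $f$.

A geometric fiber is called *normal* if it is a normal variety on which $\varphi\ne0$. It is then a normal Fano pair, with $r\Delta=\operatorname{div}\varphi$. Fibers called K-semistable are understood to be normal.

Let $\mathcal F$ be the stack of families with normal fibers. For these, $\varphi$ is the same as a map $(\Omega^n_{X/T})^{\otimes r}\otimes\mathcal L\to\mathcal O_X$. Such maps are represented by an affine scheme over $T$ [EGA III, 7.7.8]. So $\mathcal F$ is algebraic and locally of finite type, as is the stack of polarized schemes.

Over a quasi-compact base we freely replace $r$ by a multiple. We thus assume that $\mathcal L$ is relatively very ample, and that the sheaves $\mathcal R_m=f_*\mathcal L^{m/r}$ are locally free, commute with base change, and are generated as an algebra by $\mathcal R_r$. We also assume that the higher direct images vanish for $m>0$.

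The Knudsen–Mumford expansion [KnM76] gives functorial $\mathbb Q$-line bundles $\Lambda_l$ with $\det\mathcal R_m=\sum_{l=0}^{n+1}m^l\Lambda_l$. The *CM line bundle* is $\lambda=-(n+1)!\,\Lambda_{n+1}=-f_*(L^{n+1})$. In the span of the $\Lambda_l$,
$$-\frac{\det\mathcal R_m}{mN_m}\longrightarrow\frac{\lambda}{(n+1)L^n}.\tag{2.1}$$

A family has *maximal variation* if, over a dense open set of $T$, each isomorphism class of geometric fibers occurs only finitely often.

### 2.3. Norms

A *valued field* is a complete algebraically closed field $K\supseteq k$ with a real valuation $v$ that is trivial on $k$. We allow $v$ to be trivial.

Norms are written additively. So $F(as)=v(a)+F(s)$ and $F(s+s')\ge\min\{F(s),F(s')\}$, and $F(s)=\infty$ only for $s=0$. A *seminorm* may be infinite on nonzero vectors.

The *jumps* of a norm $F$ relative to a norm $\ell$ on a finite dimensional space are the numbers $F(e_i)-\ell(e_i)$, for a basis $e_i$ diagonalizing both. Such bases exist up to an arbitrarily small error, and the jumps are given by a min-max formula [BE21, §§1–2]. In particular, they are monotone and $1$-Lipschitz in each norm, and they interlace under restriction to a subspace.

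A *norm on $R$* is a norm on each $R_m$, with $F(1)=0$ and $F(ss')\ge F(s)+F(s')$. Its *homogenization* is the seminorm $\widehat F(s)=\lim_l F(s^l)/l$.

Consider a family over a normal variety $T$, with normal fibers over a dense open set $T^\circ$. Fix an ideal sheaf $\mathfrak d$ with zero locus $T\setminus T^\circ$. A *test point* is a point $t\in T(\mathcal O_K)$ whose generic point lies in $T^\circ$. We put $d(t)=v(t^*\mathfrak d)$. The lattices $t^*\mathcal R_m$ define a norm $\ell$ on the ring $R$ of $X_K$. We set
$$S_m(F)=\frac{\text{sum of the jumps of }F\text{ relative to }\ell\text{ on }R_m}{mN_m},\qquad \|F\|=\sup_{s\neq0}\frac{|F(s)-\ell(s)|}{\deg s}.$$

If $v$ is trivial, then $\ell=0$ on nonzero elements and $d(t)=0$. Norms are then called *filtrations*. For a filtration with $\|F\|<\infty$, the limit $S(F)=\lim S_m(F)$ exists [BC11], and we put $\mathrm T(F)=\sup_{s\ne0}F(s)/\deg s$.

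We will take limits along ultrafilters. Let $t_i\in T(\mathcal O_{K_i})$ be test points with $d(t_i)$ bounded. The sequences $(a_i)$ with $\lim v(a_i)>-\infty$, modulo those with $\lim v(a_i)=\infty$, form a valued field $K$. The $t_i$ define a test point $t$ over $K$, with $d(t)=\lim d(t_i)$. Norms $F_i$ on $R_m$ with $F_i-\ell$ bounded below have a limit seminorm. If $F_i-\ell$ is also bounded above, the limit is a norm and the jumps converge. Before taking limits, we may rescale each valuation and its norms by a positive constant.

### 2.4. K-stability

A *divisorial valuation* is a positive rational multiple $w$ of $\operatorname{ord}_E$, where $E$ is a prime divisor on a normal birational model of $X$. It defines a filtration of $R$. Let $A(w)$ be its log discrepancy with respect to $(X,\Delta)$. As in [BlJ20],
$$\frac{1}{n+1}\mathrm T(w)\le S(w)\le\frac n{n+1}\mathrm T(w).\tag{2.2}$$
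Indeed, take the Okounkov body of $L$ for a flag starting with $E$. Its first coordinate ranges over $[0,\mathrm T(\operatorname{ord}_E)]$ and has mean $S(\operatorname{ord}_E)$.

The pair is *K-semistable* if $A(w)\ge S(w)$ for all divisorial $w$. It is *uniformly K-stable* if $A(w)\ge\delta S(w)$ for a fixed $\delta>1$.

Let $\mathbb T\subseteq\operatorname{Aut}(X,\Delta)$ be a torus and $\xi$ a real cocharacter. For a filtration $F$ and a weight decomposition $s=\sum s_\alpha$, put
$$F_\xi(s)=\min_\alpha\big(F(s_\alpha)+\langle\xi,\alpha\rangle\big).$$
We call $F$ *invariant* if $F=F_0$. A K-semistable pair is *reduced uniformly K-stable* if, for some $\mathbb T$ and some $\gamma>0$,
$$A(w)-S(w)\ge\gamma\inf_\xi\big(\mathrm T(w_\xi)-S(w_\xi)\big)\quad\text{for all invariant divisorial }w.\tag{2.3}$$
This is the valuative form of the notion, see [Li22, XZ20]. By (2.2), for trivial $\mathbb T$ it is uniform K-stability.

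## 3. Cartier norms and valuations

### 3.1. Definitions

For $y\in(\kappa(X)^*)^n$, write $\operatorname{dlog}y=\bigwedge dy_i/y_i$. For $x=(x_0,\dots,x_n)\in R_j^{n+1}$, put
$$x_*=x_0\cdots x_n,\qquad J(x)=x_*\operatorname{dlog}(x_1/x_0,\dots,x_n/x_0)\in H^0(K_X+(n+1)jL).$$
This is the determinant of the $1$-jets of the $x_i$, so it is multilinear. Also $J(gx)=g^{n+1}J(x)$.

For $q=p^e$, let $\tau_q:H^0(K_X+qmL)\to H^0(K_X+mL)$ be the iterated Cartier operator. It is defined on rational sections too, and $\tau_q(u^q\sigma)=u\,\tau_q(\sigma)$. If $\operatorname{dlog}y\neq0$, every $h\in\kappa(X)$ is uniquely a sum $\sum h_\beta$, with $\beta\in[0,q)^n$ and $h_\beta\in\kappa(X)^qy^\beta$. Then
$$\tau_q(h\operatorname{dlog}y)=h_0^{1/q}\operatorname{dlog}y.\tag{3.1}$$

A product of $r$ sections of divisors $K_X+mL$ lies in $R$, by means of $\varphi$. The *operations* on $R$ are multiplication and the maps
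$$\Phi\big((x^i,s_i,s_i')_{i=1}^r\big)=\prod_{i=1}^r\tau_q\big(J(x^i)\,s_is_i'\big),$$
for all $q$ and all degrees for which the right side is defined and has positive degree.

In a family, the relative Cartier operator makes $\Phi$ a multilinear map of the bundles $\mathcal R_j$, with values in the $e$-th Frobenius pullback of some $\mathcal R_m$. This holds if all fibers are normal. It also holds if the base and the geometric generic fiber are normal. Indeed, in both cases sections extend across the non-smooth locus of $f$, on $X$ and on its Frobenius twists.

**Definition 3.1.** A seminorm $F$ on $R$ is *Cartier* if $F(\Phi(u_1,\dots,u_l))\ge\frac1q\sum F(u_i)$ for every $\Phi$. An *$M$-truncated* Cartier norm is defined in degrees $\le M$, and satisfies the inequalities for all operations whose inputs and output have degree $\le M$.

The lattice norms $\ell$ are Cartier. The following two constructions preserve both the jumps and the Cartier property, because the operations are defined over the base.

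- **Reduction.** Take a family with normal fibers over $\mathcal O_K$, and a norm $F$ on the generic fiber. On the special fiber, put $\overline F(\bar s)=\sup\{F(s): s\text{ lifts }\bar s\}$.
- **Specialization.** Take a family with normal fibers over any valuation ring with algebraically closed fraction field, and a filtration on the generic fiber. Intersect each filtered subspace with the lattice, and reduce.

**Lemma 3.2.** *A Cartier seminorm satisfies $F(J(x)^rz)\ge\widehat F(x_*z)+(r-1)\widehat F(x_*)$ for all $x$ and all homogeneous $z$.*

*Proof.* By (3.1), $\tau_q\big(J(x)(x_*z)^{q-1}z\big)=J(x)z$. Use this in the first factor of $\Phi$, and the same identity with $z=1$ in the other factors. Then let $q\to\infty$. ∎

### 3.2. Admissible valuations

Let $X$ be defined over a valued field $K$.

**Definition 3.3.** An *admissible valuation* is a real valued function $G$ on the nonzero elements of the spaces $\omega^j$, $j\in\mathbb Z$, such that:

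- $G(ss')=G(s)+G(s')$;
- $G$ restricts to a valuation of $K(X)$ extending $v$;
- $G(\operatorname{dlog}y)\ge0$ for all $y$.

**Lemma 3.4.** *Let $G$ be admissible, let $b=\inf_yG(\operatorname{dlog}y)$, and choose $y$ with $G(\operatorname{dlog}y)\le b+\varepsilon$. Then $G(h_\beta)\ge G(h)-n(q-1)\varepsilon$ for all $h,q,\beta$. Moreover, $G$ is a Cartier norm.*

*Proof.* Put $\partial_i=y_i\,\partial/\partial y_i$. Replacing $y_i$ by $h$ multiplies $\operatorname{dlog}y$ by $\partial_ih/h$. Hence $G(\partial_ih)\ge G(h)-\varepsilon$.

For $q=p$ we have $h_\beta=\prod_i\big(1-(\partial_i-\beta_i)^{p-1}\big)h$, so at most $n(p-1)\varepsilon$ is lost. Apply this to $(h_\beta y^{-\beta})^{1/p}$ and iterate. The total loss is at most $n(p-1)(1+p+\dots+q/p)\varepsilon=n(q-1)\varepsilon$.

By (3.1), $G(\tau_q\sigma)\ge G(\sigma)/q-n\varepsilon$, and $\varepsilon$ is arbitrary. Also $G(J(x))\ge\sum G(x_i)$. So $G$ is Cartier. ∎

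**Theorem 3.5.** *Let $F$ be a Cartier seminorm with $F(J(x)^r)<\infty$ for some $x$ with $x_0\in I$. Then for every nonzero homogeneous $g\in I$ there is an admissible $G\ge F$ with $G(g)=\widehat F(g)$. In particular, $F$ is a norm.*

*Proof.* Suppose first that $\widehat F(g)<\infty$. Consider the seminorms $G$ on $R$ that satisfy, identically,
$$G(s^l)=lG(s),\qquad G(J(x)^r)\ge r\textstyle\sum G(x_i).\tag{3.2}$$
By Lemma 3.2, $\widehat F$ is one of them. If $G(u)<\infty$, define
$$G^u(s)=\lim_l\big(G(u^ls)-lG(u)\big).$$
The sequence is nondecreasing, so $G^u\ge G$. Since $J(u^lx)=u^{l(n+1)}J(x)$, the seminorm $G^u$ again satisfies (3.2). Moreover $G^u(us)=G(u)+G^u(s)$.

Now take the set of all $G\ge F$ that satisfy (3.2) and $G(gs)=\widehat F(g)+G(s)$ for all $s$. It contains $\widehat F^g$. It is closed under suprema of chains and under $G\mapsto G^u$. A maximal element therefore has $G^u=G$ whenever $G(u)<\infty$. This means that $G(us)=G(u)+G(s)$ for all $u,s$.

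The elements with $G=\infty$ span a homogeneous prime ideal $\mathfrak p$, and $g\notin\mathfrak p$. Suppose $\mathfrak p\neq0$. A general point of $V(\mathfrak p)$ is smooth on both $V(\mathfrak p)$ and $X$, and lies outside $\Delta$. Choose $x$ with $x_1\in\mathfrak p$ such that the $x_i/x_0$ are local coordinates there. Then $J(x)^r\notin\mathfrak p$, contradicting (3.2).

So $G$ is finite on nonzero elements, and it extends to all $\omega^j$ by multiplicativity. By (3.2) it is admissible.

Finally, for the $x$ in the hypothesis, $\widehat F(x_*)<\infty$ by Lemma 3.2. The above applied to $g=x_*$ gives a finite $G\ge\widehat F$. Hence $\widehat F(g)<\infty$ for every $g\ne0$. ∎

### 3.3. Approximation by divisorial valuations

Here $X$ is defined over a trivially valued field $\kappa$. Let $w$ be divisorial, and choose étale coordinates $y'$ at a general point of $E$, with $E=\{y_1'=0\}$. Extend $w$ to a function $G_w$ by setting $G_w(\operatorname{dlog}y')=0$. Then $G_w$ is admissible, and
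$$G_w(s)=w(s)-mA(w)\qquad(s\in R_m).$$
The function $G_w$ depends only on $w$ and on the field $\kappa(X)$. For the trivial valuation put $G_w=0$.

Let $\mathcal D$ be the set of functions equal to $G_w+jb$ on $\omega^j$, where $w$ is divisorial or trivial and $b\ge0$. Equivalently, $\mathcal D$ consists of the admissible valuations whose restriction to $\kappa(X)$ is divisorial or trivial.

We use two standard facts, valid in all characteristics. First, divisorial valuations are dense among all real valuations for pointwise convergence [BoJ22, §2]. Second, by Abhyankar's inequality, they remain divisorial under finite extensions, and restrict to divisorial or trivial valuations on subfields.

**Proposition 3.6.** *Every admissible $G$ is a pointwise limit of elements of $\mathcal D$.*

*Proof.* Put $\mathcal K=\kappa(X)$ and $v=G|_{\mathcal K}$. Fix $\varepsilon$, $y$, $b$ as in Lemma 3.4, and a rational number $a\in(np\varepsilon,2np\varepsilon)$. Write the finitely many elements at which $G$ is to be approximated as $h_l(\operatorname{dlog}y)^{j_l}$. It is enough to find a divisorial or trivial $w$ with
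$$|w(h_l)-v(h_l)|<\varepsilon,\qquad G_w(\operatorname{dlog}y)\le na.$$
Then $G_w+jb$ is the required approximation when $\varepsilon$ is small.

*Step 1: Taylor expansion.* As $\mathcal K$ is separable over $\kappa(y)$, the substitution $y_i\mapsto y_i(1+u_i)$ extends to a homomorphism $\mathcal T:\mathcal K\to\mathcal K[[u]]$. The coefficient of $u^\alpha$ in $\mathcal Th$ is $\sum_\beta\binom\beta\alpha h_\beta$, for any $q>\max\alpha_i$. By Lemma 3.4 its valuation is at least $v(h)-np|\alpha|\varepsilon$.

Let $v_a$ be the Gauss valuation extending $v$ with $v_a(u_i)=a$. Then $\mathcal Th$ converges for $v_a$, and $v_a(\mathcal Th)=v(h)$.

*Step 2: reduction to finitely many inequalities.* Let $z$ be a primitive element of $\mathcal K/\kappa(y)$, with irreducible equation $P(y,z)=0$. Write each $h_l$ as a quotient of polynomials $Q(y,z)$. Let $z_N\in\mathcal K[u]$ be the truncation of $\mathcal Tz$ at order $N$. Expand
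$$P(y(1+u),z_N+\zeta)=\sum P_i\zeta^i,\qquad Q(y(1+u),z_N+\zeta)=\sum Q_i\zeta^i .$$
As $N\to\infty$, all $v_a(P_i)$ and $v_a(Q_i)$ stay bounded below, and $v_a(P_0)\to\infty$. Eventually $v_a(P_1)=v(P_z(y,z))<\infty$ and $v_a(Q_0)=v(Q(y,z))$.

So for large $N$, the Newton polygon of the first polynomial gives a root $\zeta$ of valuation $v_a(P_0)-v_a(P_1)$. For this root, $Q_0$ has strictly smaller valuation than every $Q_i\zeta^i$ with $i>0$. These statements amount to finitely many strict inequalities between valuations of elements of $\mathcal K$. Hence they persist for a divisorial $v'$ close to $v$.

*Step 3: construction of $w$.* By Hensel's lemma, the root $\zeta$ exists in the completion of $\mathcal K(u)$ for $v_a'$. Embed $\mathcal K$ in this completion by $\iota(y_i)=y_i(1+u_i)$ and $\iota(z)=z_N+\zeta$. Put $w=v_a'\circ\iota$.

The image of $\iota$ lies in a finite extension of $\mathcal K(u)$, and $v'_a$ is divisorial. So $w$ is divisorial or trivial. By Step 2, $w(h_l)$ is as close to $v(h_l)$ as we wish.

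The derivations $u_i\,\partial/\partial u_i$ do not decrease $v_a'$. Moreover
$$u_i\frac{\partial}{\partial u_i}(\iota h)=\frac{u_i}{1+u_i}\,\iota(\partial_ih),$$
since both sides are derivations in $h$ that agree on $y$. Hence $w(\partial_ih)\ge w(h)-a$. Choose $y'$ with $G_w(\operatorname{dlog}y')=0$. Since $\operatorname{dlog}y'=\det(\partial_iy_j'/y_j')\operatorname{dlog}y$, we obtain $G_w(\operatorname{dlog}y)\le na$. ∎

**Lemma 3.7.** *If $G\in\mathcal D$ and $\xi$ is a rational cocharacter of $\mathbb T$, then $G_\xi\in\mathcal D$.*

*Proof.* The action embeds $\kappa(X)$ in $\kappa(X\times\mathbb T)$, and $\omega$ in the forms relative to $\mathbb T$. It sends $s$ to $\sum s_\alpha t^\alpha$. So $G_\xi$ is the restriction of the Gauss extension of $G$ in which $t^\alpha$ has value $\langle\xi,\alpha\rangle$. In particular, it is divisorial or trivial on $\kappa(X)$.

For the coordinates $y'$ used to define $G_w$, the derivations $y_i'\,\partial/\partial y_i'$ do not decrease the Gauss extension. Hence all relative forms $\operatorname{dlog}y$ have nonnegative value, and $G_\xi$ is admissible. ∎

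## 4. Uniform convergence

**Lemma 4.1.** *Consider a family over $T\supseteq T^\circ$ as in Section 2.3. There are $j_1$ and $C$ with the following property. Let $t$ be a test point, put $d=d(t)$, and let $G$ be admissible on $X_K$. Let $\rho=\rho(G)$ be the supremum of $|G-\ell|$ in degrees $\le j_1$. Then*
$$\|G\|\le C(\rho+d),\qquad |S_{pj}(G)-S_j(G)|\le C(\rho+d)/j\quad\text{for all }j>0.$$

Summing the second inequality gives
$$|S_{p^ej}(G)-S_j(G)|\le C(\|G\|+d)/j\qquad(e\ge0).\tag{4.1}$$

*Proof.* *Step 1: choice of coordinates.* We find $x\in R_r^{n+1}$ with $\ell(x_i)\ge0$ such that $g=x_0^{np}J(x)^{pr}$ satisfies
$$\ell(gs)\le\ell(s)+Cd\quad\text{for all }s.\tag{4.2}$$
Cover $T$ by finitely many affine open sets, over each of which sections $z_0,\dots,z_n$ of $\mathcal L$ define a finite map to $\mathbb P^n$. Work over one that contains the center of $t$.

For a tuple $x$ of sections of $\mathcal R_r$, the norm of $g$ under this map is a polynomial $P_x(z)$ with regular coefficients. As $X$ is normal, $P_x(z)=gg'$ with $g'$ regular. On each fiber over $T^\circ$, some $x$ gives $g\neq0$, and hence $P_x\ne0$. So the coefficients of finitely many $P_x$ generate an ideal containing a power of $\mathfrak d$. For one of these $x$, the Gauss valuation of $P_x$ at $t$ is at most $Cd$.

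The special fiber is reduced, and each of its components surjects onto $\mathbb P^n$. Hence multiplication by $P_x(z)$ raises $\ell$ by exactly this Gauss valuation. This proves (4.2).

*Step 2: two almost isometric injections.* Let $\beta\in\mathbb N^{n+1}$ range over the $p^n$ vectors with $\beta_1,\dots,\beta_n<p$ and $|\beta|=(n+1)(p-1)$. Put $J=J(x)$ and $j_2=\deg J^r$. Define
$$\Psi_\beta:R_{pj}\to R_{j+j_2},\qquad\Psi_\beta(s)=J^{r-1}\tau_p(Jx^\beta s).$$
This is an instance of $\Phi$, because $J=\tau_p(Jx_*^{p-1})$. By (3.1),
$$gs=\sum_\beta\Psi_\beta(s)^p\cdot\frac{x_0^{np}x_*^{p-1}}{x^\beta},\tag{4.3}$$
and the last factors are monomials in $x$.

Put $A=C(\rho+d)$. For $j_1\ge j_2$ we have $G(x_i)\ge-\rho$ and $G(g)\le A$. The Cartier inequality, (4.2) and (4.3) now give, for both $F=\ell$ and $F=G$,
$$|F(x_0s)-F(s)|\le A,\qquad\Big|\min_\beta F(\Psi_\beta s)-\frac{F(s)}p\Big|\le A.\tag{4.4}$$

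*Step 3: the first estimate.* The lattices are generated in degree $r$, so $G-\ell\ge-\rho j/r$ on $R_j$. Let $u_j$ be the supremum of $G-\ell$ on $R_j$. Multiply by a power $x_0^a$ with $a<p$, and apply the maps $\Psi_\beta$. By (4.4),
$$u_j\le p\,u_{j'}+CA\quad\text{for some } j' \text{ with } j/p<j'<j/p+j_2+r.$$
Put $j_3=p(j_2+r)/(p-1)$, and take $j_1>pj_3$. For $j>j_1$ we have $0<j'-j_3<(j-j_3)/p$ and $u_j+CA\le p(u_{j'}+CA)$. By induction, $u_j=O(Aj)$.

*Step 4: the second estimate.* Put $w_j=jN_jS_j(G)$. The injections $x_0:R_j\to R_{j+r}$ and $(\Psi_\beta):R_{pj}\to R_{j+j_2}^{\oplus p^n}$ have images of codimension $O(j^{n-1})$. All jumps on their targets are $O(Aj)$. By interlacing and (4.4),
$$w_{j+r}=w_j+O(Aj^n),\qquad w_{pj}/p=p^nw_{j+j_2}+O(Aj^n).$$
Since $pjN_{pj}=p^{n+1}jN_j\,(1+O(1/j))$, the estimate follows. ∎

Every pair over an algebraically closed field is a fiber of some family. So Theorem 3.5 and Lemma 4.1 show that every Cartier filtration has $\|F\|<\infty$.

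## 5. Relation to K-stability

### 5.1. Characterization by filtrations

**Theorem 5.1.**

1. *A pair is K-semistable if and only if $S(F)\le0$ for every Cartier filtration $F$.*
2. *A K-semistable pair satisfies (2.3) for some $\gamma$ if and only if there is $C$ such that every invariant Cartier filtration $F$ has a twist with $\mathrm T(F_\xi)\le-C\,S(F)$.*
3. *In (2), one can also arrange that $\widehat{F_\xi}(g)\ge C\,S(F)\deg g$ for all eigenvectors $g\in I$. The constant depends only on $n$, $\gamma$ and the weights of $R$.*

*Proof.* Assume that the pair is K-semistable. For $G\in\mathcal D$, write $G(s)=w(s)-a\deg s$ with $a=A(w)+b$. By (2.2),
$$-a\le G(s)/\deg s\le na,\qquad S(G)\le S(w)-A(w)\le0.$$
The number $-ra$ is the minimum of $G$ on any basis of $R_r$.

Given $F$ and $g$, take $G$ from Theorem 3.5. By Proposition 3.6 there is a net $G_i\to G$ in $\mathcal D$. By the above, $\|G_i\|$ is eventually bounded. Evaluating on a basis of $R_m$ that diagonalizes $F$ gives $\liminf_i S_m(G_i)\ge S_m(F)$. Hence, by (4.1),
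$$\liminf_i S(G_i)\ge S(F).\tag{5.1}$$
So $S(F)\le0$. The converse in (1) follows by taking $F=G_w$.

The filtrations $\pm\langle\xi,\alpha\rangle$ are Cartier. By (1), the limit distribution of the normalized weights $\alpha/m$ has mean zero. So $S(F_\xi)=S(F)$ for invariant $F$. The "if" part of (2) now follows by taking $F=G_w$.

Assume (2.3). Let $F$ be invariant, let $g$ be an eigenvector, and put $\mu=-S(F)$. Replace $G_i$ by $(G_i)_0$, using Lemma 3.7. This does not change its values on eigenvectors, so (5.1) still holds. By (2.3) there are rational $\xi_i$ with
$$(\mathrm T-S)\big((G_i)_{\xi_i}\big)\le\mu/\gamma+o(1).$$
Apply (2.2) to $(G_i)_{\xi_i}\in\mathcal D$. We get $\|(G_i)_{\xi_i}\|\le C_0\mu+o(1)$, where $C_0=1+n/\gamma$.

The $\xi_i$ are bounded, because the $\|G_i\|$ are bounded and $\mathbb T$ acts faithfully. A limit point $\xi(g)$ satisfies
$$\mathrm T(F_{\xi(g)})\le C_0\mu,\qquad\widehat{F_{\xi(g)}}(g)\ge-C_0\mu\deg g.$$
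This proves (2).

For two eigenvectors $g,g'$, the weight $\alpha$ part of $R_m$ satisfies
$$F\le C_0\mu m-\max\{\langle\xi(g),\alpha\rangle,\langle\xi(g'),\alpha\rangle\}.$$
Average this over $R_m$, and let $m\to\infty$. The mean of $|\langle\xi(g)-\xi(g'),\alpha/m\rangle|$ is then at most $2(C_0+1)\mu$. This mean is a norm in $\xi(g)-\xi(g')$, since the support of the weight distribution is the full dimensional moment polytope. So one $\xi(g)$ works for all $g$, after enlarging the constant. ∎

**Corollary 5.2.** *K-semistability and condition (2.3) are invariant under extension of the algebraically closed ground field, with constants in Theorem 5.1 independent of the extension. In a family with normal fibers, uniform K-stability is preserved under generization.*

*Proof.* Use the criteria (1) and (2), together with extension of scalars and specialization of filtrations. For an extension $\kappa\subseteq\kappa'$, specialize along a valuation ring of $\kappa'$ that contains $\kappa$ and has residue field $\kappa$. ∎

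### 5.2. Behavior in families

**Lemma 5.3.** *In the situation of Lemma 4.1, take test points $t_i$, admissible valuations $G_i$ and degrees $m_i\in p^{\mathbb N}r$. Suppose that along an ultrafilter*
$$\rho(G_i)=1,\qquad d(t_i)\to0,\qquad m_i\to\infty,\qquad\lim S_{m_i}(G_i)\ge0.$$
*Then the special fiber of the limit test point is not uniformly K-stable.*

*Proof.* The limit has $d=0$, so its special fiber is normal and $\ell$ is multiplicative. By Lemma 4.1, $G=\lim G_i$ is a multiplicative Cartier norm with $\rho(G)=1$. By (4.1), its reduction has $S(\overline G)\ge0$.

Suppose the special fiber is uniformly K-stable. Theorem 5.1 gives $\mathrm T(\overline G)\le0$, that is, $G\le\ell$. As $\rho(G)=1$, there is an $s$ with $G(s)-\ell(s)=-\varepsilon<0$. Put $j=\deg s$. On the subspace $s^lR_{lj}\subseteq R_{2lj}$ we have $G-\ell\le-l\varepsilon$. The proportion of this subspace tends to $2^{-n}$. So $S(\overline G)<0$, a contradiction. ∎

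**Proposition 5.4.** *Suppose all fibers over $T^\circ$ are uniformly K-stable. Then there are $c,C$ such that, for all large $m\in p^{\mathbb N}r$, all test points $t$ and all admissible $G$,*
$$S_m(G)\le-c\|G\|+C\,d(t).$$

*Proof.* Otherwise we have $S_{m_i}(G_i)>-\|G_i\|/i+i\,d(t_i)$ with $m_i\ge i$. Then $d(t_i)<2\|G_i\|/i$. By Lemma 4.1 we may rescale so that $\rho(G_i)=1$, $\|G_i\|$ is bounded, and $d(t_i)\to0$. This contradicts Lemma 5.3. ∎

*Proof of Theorem 1.1(1).* In a family with normal fibers over a base of finite type, let $\Sigma$ be the set of points whose geometric fiber is not uniformly K-stable. By Corollary 5.2 it is closed under specialization. So it suffices to show that if $\Sigma$ is dense in a normal variety $T$, then it contains the generic point.

For $t\in\Sigma$ and $\varepsilon>0$, choose $w$ with $A(w)\le(1+\varepsilon)S(w)$. Then $S(G_w)\ge-2\varepsilon\|G_w\|$. Rescale so that $\rho(G_w)=1$, and choose $m\in p^{\mathbb N}r$ with $m\ge1/\varepsilon$. By (4.1), $S_m(G_w)\ge-C\varepsilon$. Now apply Lemma 5.3 along an ultrafilter for which $\varepsilon\to0$ and $t$ eventually lies in every dense open set. This proves openness.

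For separatedness, take two uniformly K-stable families over a discrete valuation ring, with identified generic fibers. Extend scalars to a valued field. We get two Cartier lattice norms $\ell,\ell'$ on $R$.

The reduction of $\ell'$ to the first special fiber and the reduction of $\ell$ to the second have opposite jumps. Both have $S\le0$, so both have $S=0$. By Theorem 5.1 both have $\mathrm T\le0$. Thus all jumps vanish and $\ell=\ell'$.

So the generic isomorphism extends to the total spaces and to a power of $\mathcal L$. By normality it extends to $\mathcal L$, and it respects $\varphi$. The diagonal is therefore proper. It is also affine, hence finite. The coarse space exists by [KeM97]. ∎

## 6. Semi-positivity and positivity

### 6.1. Vector bundles over curves

Let $\Gamma$ be a smooth projective curve over an algebraically closed field $k'\supseteq k$, and put $\kappa'=\overline{k'(\Gamma)}$. Degrees on finite covers of $\Gamma$ are divided by the degree of the cover.

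Let $\mathcal E$ be a vector bundle on $\Gamma$. Each line in $\mathcal E_{\kappa'}$ spans a line subbundle on a finite cover, and so has a degree. The *slope filtration* of $\mathcal E_{\kappa'}$ is
$$F(s)=\sup\{a: s\text{ lies in the span of the lines of degree}\ge a\}.$$

**Lemma 6.1.** *The sum of the jumps of $F$ is $\deg\mathcal E$.*

*Proof.* A basis of lines gives a generically bijective map from a sum of line bundles to a pullback of $\mathcal E$. So the sum is at most $\deg\mathcal E$.

Let $g$ be the genus of $\Gamma$. A bundle of minimal slope greater than $2g-1$ is globally generated. Apply this to twists of the steps of the Harder–Narasimhan filtration. It shows that the sum is at least $\deg\mathcal E-(2g+1)\operatorname{rk}\mathcal E$. On the Frobenius cover of degree $q$ the genus is unchanged, so this error is divided by $q$. ∎

Consider a family over a variety $T$. A *generic curve* is a curve $\Gamma$ as above, with a $k$-embedding $k(T)\subseteq k'(\Gamma)$. A *system* on it is a collection of vector bundles $\mathcal R_j$ on a finite cover, with geometric generic fibers $R_j$, to which the operations extend. We also allow systems truncated in some degree. By multilinearity, the slope filtration of a system is Cartier.

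A $\mathbb Q$-Cartier divisor on a projective variety is pseudo-effective if and only if it has nonnegative degree on complete intersection curves of very ample divisors on all birational models [FL17, Thm 2.22]. The normalized geometric generic member of such a family of curves is a generic curve.

### 6.2. Bounding the height of the moduli point

**Proposition 6.2.** *Suppose the family has maximal variation, and its fiber $(X,\Delta)$ over $\kappa=\overline{k(T)}$ is K-semistable. Fix $h\in k(T)$ and $0\ne g\in R_{m_0}$ with $m_0>0$. There are $m_1,m_2,C$ with the following property. If the slope filtration of an $m_2$-truncated system on a generic curve $\Gamma$ satisfies*
$$F\ge-\mu\ \text{ on }gR_{m_1-m_0},\qquad F\le\mu\ \text{ on }R_{m_2}\setminus0$$
*for some $\mu\ge0$, then $\deg(h|_\Gamma)\le C\mu$.*

*Proof.* Take $m_1>(n+1)(r+1)m_0$. Let $Z$ be the constructible set of $N_{m_1}$-tuples $(x_i)$ in $R_{m_1}$ whose span $V$ contains $gR_{m_1-m_0}$, and for which $J=J(x_0,\dots,x_n)\neq0$.

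A point of $Z$ defines a graded homomorphism from a polynomial ring to $R$, sending the variables to the $x_i$ and to $J^{m_1}$. By generic flatness and Noetherian induction, the kernels are generated in bounded degrees. Fix a large multiple $m_2$ of $m_1$. Let $a$ be the degree $m_2$ part of the kernel, viewed as a point of a Grassmannian defined over $k$. The kernel is prime, so $a$ determines it.

*Step 1: $a$ determines the pair.* Suppose a second K-semistable pair $(X',\Delta')$ of index $r$, with a section $g'$ of degree $m_0$ and a tuple $x'$ as above, gives the same point $a$.

The $x_i/x_0$ generate the function field, so the two function fields are identified. The function
$$J^{m_1}/x_0^{(n+1)m_1-1}=x_0\cdot\big(d(x_1/x_0)\wedge\dots\wedge d(x_n/x_0)\big)^{m_1}$$
is the same for both pairs. Hence $x_i=x_i'$ in $\omega^{-m_1}$, and $V=V'$.

Let $w=\operatorname{ord}_E$ for a prime divisor $E\subset X'$. Choose $s\in R_{m_1-m_0}$ with $w(s)=0$. Since $gs\in R'_{m_1}$, K-semistability and (2.2) give
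$$-m_1A'(w)\le G_w(gs)\le\big((n+1)m_0-m_1\big)A(w).$$
As $A'(w)\le1$, the choice of $m_1$ gives $A(w)<A'(w)+1/r$. Both log discrepancies lie in $\frac1r\mathbb Z$, so $A(w)\le A'(w)$.

Now $R'_j$ is cut out in $\omega^{-j}$ by the inequalities $G_w\ge-jA'(w)$ for these $w$. So $R\subseteq R'$. By symmetry $R=R'$, and the boundaries agree as well.

*Step 2: algebraic dependence.* At every scheme-theoretic point of $Z$, the element $h$ is algebraic over $k(a)$. Otherwise, conjugate by automorphisms of a large algebraically closed field over $k(a)$. This gives infinitely many geometric generic points of $T$ with the same $a$. By Step 1 their fibers are isomorphic, contradicting maximal variation.

Thus there is a relation $\sum P_l(a)h^l=0$, where the $P_l$ are forms of equal degree over $k$ in the Plücker coordinates, and the leading coefficient is nonzero. It remains valid, with nonzero leading coefficient, on a constructible subset containing the point. By compactness of the constructible topology, finitely many relations suffice. Comparing poles, $\deg(h|_\Gamma)$ is at most a constant times the Plücker height of $a$, for every point of $Z(\kappa')$.

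*Step 3: the height of $a$.* Fix $\varepsilon>0$. By assumption, we can choose $x\in Z(\kappa')$ such that each $x_i$ spans a line of degree $\ge-\mu-\varepsilon$.

Pass to a finite cover, and then to a Frobenius cover to make the genus negligible. By Riemann–Roch we can rescale the $x_i$ to be global sections of $\mathcal R_{m_1}(P)$, where $P\ge0$ has degree at most $\mu+2\varepsilon$. The monomials of degree $m_2$ in the $x_i$ and $J^{m_1}$ are then sections of $\mathcal R_{m_2}(2m_2P/m_1)$.

The height of $a$ is the degree of the subsheaf they generate. By Lemma 6.1 it is at most $N_{m_2}\big(\mu+2m_2(\mu+2\varepsilon)/m_1\big)$. Let $\varepsilon\to0$. ∎

### 6.3. Arbitrary base

*Proof of Theorem 1.2.* On a generic curve $\Gamma$, the pullbacks of the $\mathcal R_j$ form a system. By Lemma 6.1 and (2.1), its slope filtration has
$$S(F)=-\frac{\lambda\cdot\Gamma}{(n+1)L^n}.\tag{6.1}$$
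So $\lambda\cdot\Gamma\ge0$ by Theorem 5.1 and Corollary 5.2. This gives pseudo-effectivity. Nefness follows by applying it to curves in $T$.

For (2), pass to a cover of $\Gamma$ over whose function field $\mathbb T$ is defined and split. The torus need not preserve the bundles, so we modify them. Order the characters lexicographically. Filter $\mathcal R_j$ by the subbundles with generic fibers $\bigoplus_{\beta\ge\alpha}R_{j,\beta}$, and take the associated graded bundle.

The operations are equivariant, so they respect these filtrations. Hence the graded bundles again form a system, with the same degrees. Its slope filtration $F$ is invariant and satisfies (6.1).

For rational $\xi$, take a cover of degree $N$ with $N\xi$ integral, and a point $P$ on it. Twisting the weight $\alpha$ summands by $\langle N\xi,\alpha\rangle P$ gives a system with slope filtration $F_\xi$.

Fix, independently of $\Gamma$, a tuple $x$ of eigenvectors with $x_0\in I$ and $g=J(x)^r\ne0$. By Theorem 5.1(3) and Lemma 3.2, some twist satisfies
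$$\mathrm T(F_\xi)\le C\,\lambda\cdot\Gamma,\qquad F_\xi(gz)\ge-C(\lambda\cdot\Gamma)\deg(gz)$$
for all homogeneous $z$. Here $C$ does not depend on $\Gamma$.

Approximate $\xi$ by rational cocharacters, and apply Proposition 6.2 to a transcendence basis $h_1,\dots,h_e$ of $k(T)$. We obtain
$$\sum\deg(h_i|_\Gamma)\le C\,\lambda\cdot\Gamma.$$
On a model of $T$ where the $h_i$ are morphisms to $\mathbb P^1$, the sum $A$ of their polar divisors is big. We have shown that $C\lambda-A$ is pseudo-effective. So $\lambda$ is big.

For (3), apply (1) and (2) to a generically finite normal projective cover of each integral closed subspace. Then use the Nakai–Moishezon criterion [Kol90, Thm 3.11]. ∎

## 7. Invariant sections

Let $U\subseteq\mathrm M$ be quasi-compact and open, and let $\mathcal U$ be the corresponding stack. We may assume that the Hilbert polynomial is constant on $U$. There is a finite surjection onto $\mathcal U$ from a normal scheme [EHKV01, Thm 2.7]. Enlarge $r$ so that Proposition 5.4 holds on this cover for all $m\in p^{\mathbb N}r$.

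Fix $r'\in p^{\mathbb N}r$ with $r'\ge j_1$. Take it so large that every fiber has a tuple $x$ with $x_0\in I$ and with $J(x)^r\neq0$ of degree $\le r'$. For $m\in p^{\mathbb N}r'$, put
$$\theta_m=S_m+\frac{S_r+S_{r'}}m,\qquad
\Theta_m=-\frac{\det\mathcal R_m}{mN_m}-\frac1m\Big(\frac{\det\mathcal R_r}{rN_r}+\frac{\det\mathcal R_{r'}}{r'N_{r'}}\Big).$$

We will use the following observation twice. Take $M_i$-truncated Cartier norms $F_i$ at test points $t_i$, with $M_i\to\infty$. Suppose that $d(t_i)$ is bounded and that $F_i-\ell$ is bounded in degrees $r,r',m$. Then $F_i-\ell$ is bounded below in each degree, and the limit is a Cartier seminorm that is finite in degrees $\le r'$. So Theorem 3.5 applies to the limit.

**Proposition 7.1.** *There is $C$, independent of $m$, such that the following holds for $M\gg m$. For every nonzero $M$-truncated Cartier filtration $F$ on a geometric fiber over $\mathcal U$, the number $\mu=-\theta_m(F)$ is positive, and*
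$$F(s)\le C\mu\deg s,\qquad F(J(x)^rz)\ge-C\mu\deg(J(x)^rz)$$
*whenever $s\ne0$, $x_0\in I$, and the displayed degrees are at most $m$.*

*Proof.* First let $F$ be untruncated. For every $G\ge F$ given by Theorem 3.5, Proposition 5.4 yields
$$c\|G\|\le-S_j(G)\le-S_j(F)\qquad(j=r,r',m).$$
So $\|G\|\le\mu/c$. Together with Lemma 3.2, this gives both inequalities with $C=2/c$. If $\mu=0$, then $F\le0$, and $F$ vanishes in degrees $r,r',m$.

Now take $C=3/c$. Suppose there are counterexamples with $M\to\infty$ that are nonzero in one of these three degrees. Rescale them so that the maximum of $|F|$ in these degrees is $1$. Their limit has $\mu>0$ and satisfies the inequalities with $2/c$, a contradiction.

Finally, suppose $F$ vanishes in degrees $r$ and $r'$. Then $F\ge0$, and $F$ vanishes in all degrees $\le r'$. Let $s\neq0$ have minimal degree with $F(s)>0$. As in the proof of Lemma 4.1, some $\Psi_\beta(x_0^as)$ is nonzero and of smaller degree. It is the output of an operation with $s$ as an input, so it also has $F>0$. This is impossible, so $F=0$. ∎

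Let $\mathbb G=\prod_{0<j\le M}\mathrm{GL}(N_j)$. Let $\mathbb A$ be the representation of $\mathbb G$ that parametrizes collections of multilinear maps of the same types as the operations in degrees $\le M$. The structure constants define a morphism $\mathcal U\to[\mathbb A/\mathbb G]$, and a multiple of $\Theta_m$ comes from a character of $\mathbb G$.

A one-parameter subgroup has a limit at a point coming from $\mathcal U$ exactly when its filtration is Cartier. Its weight is then proportional to $\theta_m$. By Proposition 7.1 and the Hilbert–Mumford criterion [Kin94, Prop. 2.5], $\mathcal U$ maps to the stable locus.

The GIT quotient $Q_{m,M}$ is projective. Indeed, the one-parameter subgroup given by $F=-j-1$ on $R_j$, $j>0$, makes all the inequalities strict. So it contracts $\mathbb A$ to the origin, and there are no nonconstant invariants.

For large $M$, multiplication determines $X$, and a nonzero output $J(x)^r$ then determines $\Delta$. So $U\to Q_{m,M}$ is quasi-finite and separated. By Zariski's main theorem, *$U$ is a quasi-projective scheme.*

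Stability persists under small changes of the character, since there are only finitely many GIT chambers. The corresponding $\mathbb Q$-line bundles are pulled back from GIT quotients, and they span all the $\det\mathcal R_j$ with $j\le M$. Hence *all the $\Lambda_l$ descend to $U$.*

## 8. An ampleness criterion

Let $Y$ be a projective scheme, $H$ an ample divisor, and $D$ an effective Cartier divisor. Put $U=Y\setminus D$.

A *boundary divisor* is a $\mathbb Q$-Cartier divisor supported outside $U$, on a blow-up of $Y$ with center outside $U$. We identify it with its pullbacks. Inequalities, nefness and bigness are understood on normalizations of sufficiently high models. Restriction to a closed subset means restriction to its strict transform.

Maxima and minima of boundary divisors exist, by blowing up sums of fractional ideals. Also, boundary divisors extend from the closure of any closed subscheme of $U$. To see this, add a multiple of $D$ to make the divisor effective, extend its ideal, and blow up.

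**Theorem 8.1.** *Let $\Lambda$ be a $\mathbb Q$-line bundle on $Y$, and let $B_1\le B_2\le\cdots$ be boundary divisors. Assume that:*

1. *$\Lambda+B_i+\varepsilon_iH$ is nef, where $\varepsilon_i\ge0$ tends to $0$;*
2. *for each subvariety $V$ meeting $U$, some $(\Lambda+B_i)|_V$ is big.*

*Then $\Lambda|_U$ is ample.*

*Proof.* We prove the following by Noetherian induction on reduced closed subsets $Z$ in which $Z\cap U$ is dense.

*Claim.* There are $\eta>0$, an index $i$ and a boundary divisor $B\le B_i-\eta D$ on $Z$ such that $\Lambda+B-\eta H$ is nef on $Z$.

The case $Z=Y_{\mathrm{red}}$ proves the theorem. Indeed, extend $B$ to $Y$. On the relevant blow-up, $\eta H$ minus a small exceptional divisor is ample. Adding it to $\Lambda+B-\eta H$ gives an ample extension of $\Lambda|_U$.

*Step 1: a fixed section.* Let $V$ be a component of $Z$. By (2), there are $i_0$, a rational $c>0$ and $l>0$ for which
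$$l\,(\Lambda+B_{i_0}-cH-cD)$$
has a nonzero section $s$ on a normal model of $V$. We may assume that $s$, extended by zero to the other components, is regular on $Z\cap U$. For this, multiply a high power of $s$ by a section of a multiple of $H$ lying in the conductor of $Z$, and decrease $c$.

Let $Z_1\subsetneq Z$ be the closure of $\{s=0\}\cap U$. Apply the induction hypothesis to $Z_1$, and increase $i_0$ if necessary. Extend the resulting divisor to $Z$ and take a minimum. We get $\eta_1>0$ and a boundary divisor $\widetilde B$ on $Z$ such that
$$\widetilde B\le B_{i_0}-\eta_1D,\qquad\Lambda+\widetilde B-\eta_1H\ \text{ is nef on }Z_1.$$

Fix a normal model $Z'$ carrying $\widetilde B$ and $B_{i_0}$. Locally on $Z'$, let $u$ be an equation of $D$. Let $\bar s$ be the function representing $s$ as a section of $l(\Lambda+B_{i_0}-cH)$. Choose $a$ such that $(\bar s):u^a=(\bar s):u^\infty$ everywhere. This ideal defines the closure of the part of $\{s=0\}$ lying over $U$.

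*Step 2: gluing.* Choose a rational $\nu\in(0,1)$ with $l\eta_1/\nu\ge a$. Then choose $i\ge i_0$ with $\varepsilon_i\le\nu c/2$, and put $\eta=\min\{\eta_1,\nu c/2\}$.

Let $\sigma$ be $1/l$ times the divisor of $s$ as a rational section of $l(\Lambda-cH)$, with $\sigma=+\infty$ on the components where $s=0$. Define
$$B=\max\{\widetilde B,\ (1-\nu)B_i-\nu\sigma\}.$$
That is, we clear denominators and blow up the sum of the two fractional ideals. This sum is trivial over $U$, so $B$ is a boundary divisor. Since $-\sigma\le B_{i_0}-cD$ and $B_{i_0}\le B_i$, we have $B\le B_i-\eta D$.

On the normalized blow-up, suitable multiples of
$$B-\widetilde B\qquad\text{and}\qquad B-(1-\nu)B_i+\nu(\Lambda-cH)$$
have sections $e_1$ and $e_2$ without common zeros. Let $\Gamma$ be an irreducible curve on this model.

If $e_2|_\Gamma\neq0$, the second divisor has nonnegative degree on $\Gamma$. Adding the nef divisor $(1-\nu)(\Lambda+B_i+\varepsilon_iH)$ gives $(\Lambda+B-\eta H)\cdot\Gamma\ge0$.

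If $e_2|_\Gamma=0$, then $B=\widetilde B$ near $\Gamma$. There the divisor of $e_2$ is a positive multiple of
$$\widetilde B-(1-\nu)B_i+\nu\sigma\ \le\ \nu(\sigma+B_{i_0})-\eta_1D.$$
By the choice of $\nu$, the function $\bar s/u^a$ is regular near $\Gamma$ and vanishes on it. Every element of $(\bar s):u^a$ is a multiple of this function. Hence $\Gamma$ maps into the strict transform of $Z_1$. Therefore
$$(\Lambda+B-\eta_1H)\cdot\Gamma=(\Lambda+\widetilde B-\eta_1H)\cdot\Gamma\ge0.$$
This proves the claim. ∎

## 9. Proof of the main theorem

*Proof of Theorem 1.1(2).* By Section 7, we can write $U=Y\setminus D$ as in Section 8, with $Y$ chosen so that all the $\Lambda_l$ extend to it. Fix such extensions. They give extensions $\overline\Theta_m$ of $\Theta_m$ and $\Lambda$ of $\lambda/((n+1)L^n)$. By (2.1), $\overline\Theta_m\to\Lambda$. We verify the hypotheses of Theorem 8.1.

*Step 1: a reference family.* There is a generically finite surjection $T\to Y$, from a disjoint union of normal projective varieties, with the following property: $T$ carries a family whose restriction to the preimage $T^\circ$ of $U$ is pulled back from $\mathcal U$.

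To construct it, compactify a finite cover of $\mathcal U$, and extend the family flatly using the Hilbert scheme. By the reduced fiber theorem [Tem10, Thm 3.5.5], after an alteration of the base, a finite birational modification of the total space is flat with geometrically reduced fibers. This modification is trivial over $T^\circ$, where the total space is normal. After twisting $\mathcal L$ by a negative multiple of $D$, the map $\varphi$ extends too.

Take $\mathfrak d=\mathcal O_T(-D)$. Enlarge $r$ so that Proposition 5.4 holds on $T$ for all $m\in p^{\mathbb N}r$, and apply Section 7 with this $r$.

*Step 2: nef extensions.* Choose semi-invariants $f_1,\dots,f_e$ of equal weight that define a projective embedding of $Q_{m,M}$. They give sections of a multiple $N\Theta_m$ without common zeros on $U$. Resolving the resulting rational map from $Y$ gives a boundary divisor $B_{m,M}$ such that $\overline\Theta_m+B_{m,M}$ is nef.

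The family over $T$ gives another extension of $\Theta_m$. It has the form $\overline\Theta_m+E_m$, where the boundary divisors $E_m$ converge in a finite dimensional space. Computing with this extension, define for a test point $t$
$$\psi_{m,M}(t)=\min_i v(f_i(t))/N\ \ge0.$$
Then $v(B_{m,M})=v(E_m)-\psi_{m,M}(t)$.

Evaluate the $f_i$ in bases that diagonalize both $\ell$ and an $M$-truncated Cartier norm $F$. This gives
$$\theta_m(F)\le\psi_{m,M}(t).\tag{9.1}$$
If $t$ comes from a discrete valuation, equality holds for some $F$. Indeed, by GIT semistable reduction, after a finite extension there are lattices preserved by the operations whose reduction is semistable.

*Step 3: almost monotonicity.* We claim the following. Given $\varepsilon>0$, for all large $m'$, all $M'\gg m'$, all $m\ge m'$ and all $M\gg m,M'$, we have
$$\psi_{m,M}\le\psi_{m',M'}+\varepsilon d\quad\text{on the divisorial valuations of }T.\tag{9.2}$$

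Fix $m',M',m$, and suppose this fails for $M_i\to\infty$. By Step 2, there are test points $t_i$ and $M_i$-truncated Cartier norms $F_i$ with
$$\theta_m(F_i)>\psi_{m',M'}(t_i)+\varepsilon d(t_i).$$
Rescale so that $d(t_i)$ plus the supremum of $|F_i-\ell|$ in degrees $r,r',m$ equals $1$. Pass to the limit $(t,F)$, and put $d=d(t)$. Theorem 3.5 gives an admissible $G\ge F$. Then
$$\theta_m(G)\ge\theta_m(F)\ge\psi_{m',M'}(t)+\varepsilon d\ge0.$$
Proposition 5.4 now gives $\|G\|\le Cd$.

As $G$ is Cartier, (9.1) and (4.1) give
$$\psi_{m',M'}(t)\ge\theta_{m'}(G)\ge\theta_m(G)-Cd/m'\ge\psi_{m',M'}(t)+(\varepsilon-C/m')\,d.$$
Here $C$ does not depend on $m$, $m'$ or $M'$. For $m'>C/\varepsilon$ we conclude that $d=0$, and so $G=\ell$. Thus $F\le\ell$ and $\theta_m(F)\ge0$. This forces $F=\ell$ in degrees $r,r',m$, contradicting the normalization. So (9.2) holds.

By (9.2), we can choose $m_i\to\infty$ and $M_i\gg m_i$ with
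$$B_{m_{i+1},M_{i+1}}\ge B_{m_i,M_i}-2^{-i}D.$$
The divisors $B_i=B_{m_i,M_i}-2^{1-i}D$ are then increasing. The difference between $\Lambda+B_i$ and the nef divisor
$$P_i=\overline\Theta_{m_i}+B_{m_i,M_i}$$
is a class on $Y$ that tends to zero. This gives hypothesis (1) of Theorem 8.1.

*Step 4: bigness on subvarieties.* Let $V\subseteq Y$ be a subvariety meeting $U$. Take a normal projective generically finite cover $V'$ of $V$, a dense open set of which maps to $\mathcal U$. The induced family has maximal variation. On its geometric generic fiber, fix $g=J(x)^r\neq0$ with $x_0\in I$. As in the proof of Theorem 1.2, let $A$ be the big divisor given by a transcendence basis of $k(V')$.

Let $\Gamma$ be a generic curve of $V'$. By GIT semistable reduction, after a finite cover the generic point of $\Gamma$ extends to a map from $\Gamma$ to the semistable part of $[\mathbb A/\mathbb G]$. This map is an $M_i$-truncated system on which $\Theta_{m_i}$ has degree $P_i\cdot\Gamma$. By Lemma 6.1, its slope filtration has $-\theta_{m_i}(F)=P_i\cdot\Gamma$.

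For large $i$, the degree $m_i$ exceeds the degrees required by Proposition 6.2. Propositions 7.1 and 6.2 then give
$$A\cdot\Gamma\le C\,P_i\cdot\Gamma,$$
with $C$ independent of both $\Gamma$ and $i$. So $P_i-A/C$ is pseudo-effective for all large $i$. Since $A$ is a fixed big divisor, $(\Lambda+B_i)|_V$ is big for large $i$. This is hypothesis (2).

By Theorem 8.1, $\lambda$ is ample on $U$. ∎
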